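\documentclass{amsart}
\usepackage{amssymb, enumerate, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hK}{\widehat{K}}

\begin{document}

\title{On forms of affine space without rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct varieties over $\QQ$ which become isomorphic to an affine space over $\overline{\QQ}$ and have no rational point. In particular, affine spaces of large dimension have non-trivial separable forms. Such varieties exist over every infinite finitely generated field, over every non-archimedean local field and over $\CC(x,y)$.
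\end{abstract}

\maketitle

A \emph{form} of $\AA^{n}$ over a field $K$ is a $K$-scheme $X$ with $X_{K^{s}}\simeq\AA^{n}_{K^{s}}$, where $K^{s}$ is a separable closure. Inseparable forms, which exist already for $n=1$ \cite{russell}, are not considered here.

Is every form of $\AA^{n}$ isomorphic to $\AA^{n}_{K}$? This question goes back to Shafarevich and Kambayashi, and it is one of the standard problems about affine space \cite[Remark 4]{kraft}. The recent exposition \cite{ghosh} records it as open for every $n\ge 3$. The main known results are the following.

\begin{itemize}
\item The answer is positive for $n\le 2$. The case $n=2$ was announced by Shafarevich in 1966 \cite{shafarevich} and proved by Kambayashi in 1975 \cite{kambayashi}.
\item For $n=3$ the answer is positive under additional hypotheses, such as the presence of suitable group actions \cite{koras-russell} \cite{dgl}.
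\item Every form has a rational point if $K$ is finite, by the trace formula, or if $K$ is the function field of a complex curve, by the theorem of Graber, Harris and Starr from 2003 \cite{ghs}.
\item In 2015, O. Haution proved that in characteristic $0$ every form has a zero-cycle of degree $1$. He also proved that every form has a rational point if, for some prime $q\neq\operatorname{char}K$, all finite extensions of $K$ have degree a power of $q$ \cite[\S 3.5]{haution}.
\end{itemize}

These results leave open whether a form must have a rational point. The usual obstructions are of no help: in characteristic $0$ a form has index $1$, trivial geometric fundamental group, and only constant Brauer classes.

\subsection*{Forms without rational points}

We show that rational points need not exist, even after completing the base field.

\begin{theorem}\label{theorem:main}
Let $K$ be a field with a discrete valuation whose residue field is finite or Hilbertian, and let $\hK$ be the completion. For all sufficiently large $n$, there exists a form $X$ of $\AA^{n}$ over $K$ such that $X(\hK)=\emptyset$.
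\end{theorem}

For instance, for every prime $p$ there is a form over $\QQ$ with no $p$-adic point. These forms answer the question above in a strong way: they stay non-trivial after multiplication by any affine space, and they are not even unirational over $K$. They also show that Haution's zero-cycle cannot be replaced by a point. Varieties of index $1$ without rational points were known among conic bundles \cite{ct-coray} and homogeneous spaces \cite{florence} \cite{parimala}.

The dimension given by the proof is very large, and we obtain nothing for $n=3$ or for $K=\RR$.

\subsection*{Classical base fields}

For three families of fields, Theorem~\ref{theorem:main} and the positive results above give a complete picture.

\begin{theorem}\label{theorem:fields}
Consider the statement: some affine space has a form over $K$ without rational points.
\begin{enumerate}[(i)]
\item If $K$ is finitely generated, it holds if and only if $K$ is infinite.
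\item If $K$ is a local field, it holds if and only if $K$ is non-archimedean.
\item If $K$ is finitely generated over $\CC$, it holds if and only if $K/\CC$ has transcendence degree at least $2$.
\end{enumerate}
\end{theorem}

\subsection*{Ingredients}

We start with an affine space and modify it finitely many times. Each modification is again a form, and has no $\hK$-points above a prescribed closed subset.

To recognize forms we use Asanuma's structure theorem for affine fibrations \cite{asanuma}. Our hypersurfaces are variants of affine modifications \cite{kaliman-zaidenberg}. The same circle of ideas surrounds the recent counterexamples to cancellation \cite{openai} \cite{adww}, which we do not use; those varieties are not geometrically affine spaces.

The absence of rational points comes from Oliver's fixed point free actions on discs \cite{oliver}, in the collapsible version provided by Adiprasito and Benedetti \cite{ab}. Collapsing such a complex produces a decomposition into lines, which the Galois group does not preserve. We record these decompositions with the following device, modelled on the decision trees of \cite{kss}.

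\subsection*{Dissections}

Closed subsets carry the reduced structure, also after extension of scalars. Let $Z$ be a reduced affine scheme of finite type over a field $F$. The \emph{dissection of depth $0$} of $Z$ has $Z$ as its only \emph{piece}. A \emph{dissection of depth $m+1$} consists of a regular function $\phi$ on $Z$ and, for every extension $F'/F$ and every $c\in F'$, a dissection of depth $m$ of $Z_{F'}\cap\{\phi=c\}$. Its pieces are all the pieces of these dissections.

We use the following rules freely. Dissections extend to larger fields and pull back along morphisms of affine schemes. The depth can be increased by taking $\phi=0$. If the pieces have dissections of bounded depth, these combine to a dissection of $Z$. Finally, if $T\subset\AA^{a}$ is closed, cutting $T\times Y$ along the coordinates of $T$ gives a dissection of depth $a$ whose non-empty pieces are copies of $Y$.

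If $h$ is a regular function, an \emph{$h$-line} is a closed subscheme which $h$ maps isomorphically onto $\AA^{1}$. We say that $h$ \emph{rules $Z$ with depth $m$} if $Z$ has a dissection of depth $m$ whose pieces are finite, possibly empty, disjoint unions of $h$-lines.

We also need a relative notion. Let $A\subset Z$ be closed, and let $f$ and $g=(g_{1},\dots,g_{s})$ be regular functions, with $s=0$ allowed. We say that $(f,g)$ \emph{rules $Z$ outside $A$} if $Z$ has a dissection in which every piece is either contained in $A$, or is an $f$-line, disjoint from $A$, on which all the $g_{j}$ are constant.

\section{A criterion for stable triviality}\label{section:stable}

Call a polynomial $P$ in $N$ variables over a field $F$ \emph{stably trivial} if, for some $e$, the product of the scheme $\{P=0\}$ with $\AA^{e}$ is isomorphic to $\AA^{N-1+e}_{F}$. Such a polynomial is non-zero.

\begin{proposition}\label{proposition:stable}
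Let $F$ be an infinite field, $n\ge 5$ and $D\ge 2$. Let $q_{1},\dots,q_{s},h\in F[x_{1},\dots,x_{n}]$, and let $Z\subset\AA^{n}$ be the set of common zeros of the $q_{j}$. If $h$ rules $Z$ with depth $m$, then the polynomial
\[P=\sum_{j=1}^{s}\eta_{j}q_{j}+h+\sum_{i=1}^{m}z_{i,1}\cdots z_{i,D}\]
in the variables $x,\eta,z$ is stably trivial.
\end{proposition}

Each monomial $z_{i,1}\cdots z_{i,D}$ will pay for one step of the dissection. We need two lemmas.

\begin{lemma}\label{lemma:fibres}
Let $P\in F[c_{1},\dots,c_{a},x_{1},\dots,x_{N}]$. Assume that the specialization of $P$ at every scheme-theoretic point of $\operatorname{Spec}F[c]$ is stably trivial over the residue field. Then $P$ is stably trivial.
\end{lemma}

\begin{proof}
Asanuma's theorem \cite[Theorem 3.4]{asanuma} says the following. Let $R$ be noetherian, and let $S$ be a flat, finitely generated $R$-algebra whose fibres at all primes are polynomial rings in the same number of variables. Then some polynomial ring over $S$ is isomorphic to the symmetric algebra of a finitely generated projective module over a polynomial ring over $R$. If $R=F[c]$, this module is free by the Quillen--Suslin theorem.

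The hypersurface $X=\{P=0\}$ is flat over $\AA^{a}$, since $P$ is non-zero on every fibre. An isomorphism $X_{c}\times\AA^{e}\simeq\AA^{N-1+e}$ at a point $c$ spreads out to a dense open subset of the closure of $c$. By noetherian induction, one value of $e$ works for all $c$. Now apply Asanuma's theorem to $X\times\AA^{e}\to\AA^{a}$.
\end{proof}

\begin{lemma}\label{lemma:union}
If $h$ rules two disjoint closed subsets of $\AA^{n}$ with depth $m$, it rules their union with depth $m$.
\end{lemma}

\begin{proof}
This is clear for $m=0$. For $m>0$, the first functions of the two dissections glue to a function on the union. Its fibres are disjoint unions of two fibres, and we conclude by induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:stable}]
We argue by induction on $m$, for all infinite fields at once.

{\bf Case $m=0$, $Z=\emptyset$.} Every specialization of the variables $x$ turns $P$ into a polynomial of degree $1$ in $\eta$, so Lemma~\ref{lemma:fibres} applies. This case does not require $n\ge5$.

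{\bf Case $m=0$, $Z\neq\emptyset$.} Now $Z$ is a disjoint union of $h$-lines. We straighten them by the usual method of spare coordinates \cite{kaliman} \cite{srinivas}.

The secant directions, the tangent directions and the points at infinity of the smooth curve $Z$ lie in a closed subset of $\PP^{n-1}$ of dimension at most $2$. Since $n\ge5$, a general line avoids this subset. Hence, after a linear change of coordinates, $x_{1},\dots,x_{n-2}$ generate the ring of functions of $Z$. Adding polynomials in these coordinates to $x_{n-1}$ and $x_{n}$, we arrange that $x_{n}=h$ on $Z$ and that $x_{n-1}$ takes distinct constant values on the lines. Then $x_{n-1},x_{n}$ also generate the ring of functions of $Z$. Subtracting polynomials in them from $x_{1},\dots,x_{n-2}$, we get
\[Z=T\times\AA^{1},\qquad h|_{Z}=x_{n},\]
where $T\subset\AA^{n-1}$ is a finite set of rational points.

Specialize $x_{1},\dots,x_{n-1}$. At a point of $T$, the polynomial $P$ becomes $x_{n}$. At any other point the $q_{j}$ have no common zero, and we are in the previous case. Lemma~\ref{lemma:fibres} concludes.

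{\bf Case $m>0$.} Let $\phi\in F[x]$ restrict to the first function of the dissection. For $l<D$, replace the variable $z_{m,l}$ by $c_{l}=\phi-z_{m,l}$, and specialize the $c_{l}$ at a point with residue field $F'$. The last monomial of $P$ becomes
\[z_{m,D}\prod_{l<D}(\phi-c_{l}).\]
Thus we obtain a polynomial of the same shape over $F'$, with $m-1$ monomials and with the additional equation $q_{s+1}=\prod_{l<D}(\phi-c_{l})$. The new zero set is a disjoint union of finitely many sets $Z_{F'}\cap\{\phi=c\}$ with $c\in F'$. By Lemma~\ref{lemma:union}, $h$ rules it with depth $m-1$. The induction hypothesis and Lemma~\ref{lemma:fibres} finish the proof.
\end{proof}

\section{Removing rational points}\label{section:removal}

Let $K$ be as in Theorem~\ref{theorem:main}, with valuation $v$, uniformizer $t$ and residue field $k$. The field $k$ has separable extensions of every degree. Lifting minimal polynomials, for every $D$ we obtain a separable extension of $K$ of degree $D$ which gives an unramified field extension of $\hK$. Its norm form is a product of $D$ independent linear forms over $K^{s}$, and its non-zero values over $\hK$ have valuation divisible by $D$.

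By an \emph{affine bundle} we mean a torsor under a vector bundle.

\begin{proposition}\label{proposition:removal}
Let $W$ be a form of an affine space over $K$, let $A\subset Z\subset W$ be closed subsets, and let $f,g_{1},\dots,g_{s}$ be regular functions on $W$. Assume that:
\begin{enumerate}[(i)]
\item $A(\hK)=\emptyset$;
\item $v(f)\ge\min(0,v(g_{1}),\dots,v(g_{s}))$ at every point of $Z(\hK)$;
\item over $K^{s}$, $(f,g)$ rules $Z$ outside $A$.
\end{enumerate}
Then there are a form $W'$ of an affine space and a morphism $W'\to W$ such that no $\hK$-point of $W'$ lies above $Z$, and $W'\to W$ is a composition of affine bundles above $W\setminus Z$.
\end{proposition}

Roughly, we add to $f$ the cube of a function of the $g_{j}$. This does not disturb the lines, but by (ii) it restricts the valuations that $f$ can take. There are no lines inside $A$, so we create them with an auxiliary variable. The next lemma lets us do this while keeping the restriction on valuations.

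\begin{lemma}\label{lemma:greenberg}
Let $A\subset\AA^{n}_{K}$ be closed, with $A(\hK)=\emptyset$. There are finitely many polynomials $\theta_{l}$ over $K$, vanishing on $A$, such that $\min_{l}v(\theta_{l}(x))\le0$ for every $x\in\hK^{n}$.
\end{lemma}

\begin{proof}
Let $R$ be the valuation ring of $\hK$. We use Greenberg's theorem \cite[Theorem 1]{greenberg}: for a finite system of polynomials over $R$ there are integers $\rho_{0},c\ge1$ and $c'\ge0$ such that every solution modulo $t^{\rho}$, with $\rho\ge\rho_{0}$, is congruent modulo $t^{\lfloor\rho/c\rfloor-c'}$ to an exact solution.

Choose equations $a_{i}$ of $A$ over $K$ with integral coefficients, and let $\tilde a_{i}$ be their homogenizations with respect to a new variable $x_{0}$. Every common zero of the $\tilde a_{i}$ in $R^{n+1}$ has $x_{0}=0$. By Greenberg's theorem, there is an integer $b\ge1$ such that
\[\min_{i}v(\tilde a_{i}(\tilde x))\le b\,(v(x_{0})+1)\]
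for all $\tilde x\in R^{n+1}$ with $x_{0}\ne0$.

Given $x\in\hK^{n}$, put $\mu=-\min(0,v(x_{1}),\dots,v(x_{n}))$ and $\tilde x=t^{\mu}(1,x)$. We get $\min_{i}v(a_{i}(x))\le b(\mu+1)$. Hence the polynomials $t^{-b}a_{i}$ and $t^{-b}x_{j}^{b}a_{i}$ have the required property.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:removal}]
Fix a closed embedding $W\subset\AA^{n}$ with $n\ge1$, and choose polynomials $\theta_{l}$ for $A$ as in Lemma~\ref{lemma:greenberg}. Let $a_{1},\dots,a_{b}$ generate the ideal of $A$ in $W$; allowing repetitions, we take $b\ge5$. Consider
\[Y=W\times(\AA^{n})^{b}\times\AA^{1},\]
with points $(w,\xi_{1},\dots,\xi_{b},\tau)$, and the map $x:Y\to\AA^{n}$ given by
\[x=w+\sum_{i}a_{i}(w)\xi_{i}.\]
List the functions $g_{j}(w)$ and $\tau\theta_{l}(x)$ as $\gamma_{1},\dots,\gamma_{e}$, and set
\[\Theta=\sum_{j=1}^{e}t^{-j}\gamma_{j}^{e},\qquad h=f+\tau+\Theta^{3}.\]
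Denote by $Z'\subset Y$ the inverse image of $Z$.

{\bf Step 1.} We show that $h$ rules $Z'$ over $K^{s}$. Pull back the dissection given by (iii).

Above a piece contained in $A$ we have $x=w$, so all the $\theta_{l}(x)$ vanish and $h-\tau$ depends only on $w$. Cutting along the coordinates of $w$ and of the $\xi_{i}$, we obtain $h$-lines.

Any other piece is an $f$-line $\Lambda=\operatorname{Spec}F[f]$ disjoint from $A$. The row $(a_{1},\dots,a_{b})$ is unimodular over the principal ideal domain $F[f]$, so it is the first row of an invertible matrix. Therefore the inverse image of $\Lambda$ has coordinates $f,x,\xi_{2}',\dots,\xi_{b}',\tau$. The $g_{j}$ are constant on $\Lambda$, so $h-f$ depends only on $x$ and $\tau$. Cutting along all coordinates except $f$, we obtain $h$-lines.

In both cases the number of cuts is bounded. Hence $h$ rules $Z'$ with some depth $m\ge1$, and so does $h-t^{-1}$.

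{\bf Step 2.} We define $W'$. Let $N$ be an unramified norm form of degree $D=3m$, as above, and let $q_{1},\dots,q_{s'}$ generate the ideal of $Z$ in $W$. Let $X\subset Y\times\AA^{s'}\times(\AA^{D})^{m}$ be the hypersurface
\begin{equation}\label{equation:main}
\sum_{j=1}^{s'}\eta_{j}q_{j}(w)+h+\sum_{i=1}^{m}t^{3i-2}N(z_{i})=t^{-1}.
\end{equation}
Over $K^{s}$, the variety $Y$ is an affine space of dimension at least $5$, and each $t^{3i-2}N(z_{i})$ is a product of $D$ coordinates. By Proposition~\ref{proposition:stable}, the product $W'$ of $X$ with a suitable affine space is a form.

Above $W\setminus Z$ the $q_{j}$ have no common zero. There, the solutions $\eta$ of \eqref{equation:main} form an affine bundle over the space of the remaining variables. So $W'\to W$ is a composition of affine bundles above $W\setminus Z$.

{\bf Step 3.} Suppose that $X$ has a $\hK$-point with $w\in Z$. We claim that at this point either $v(h)\ge0$ or $v(h)\in3\ZZ$. This is clear if $v(f+\tau)\ge0$. If $v(f+\tau)<0$, then (ii) and the choice of the $\theta_{l}$ give an index $j$ with $v(\gamma_{j})\le v(f+\tau)$. The non-zero terms of $\Theta$ have distinct valuations modulo $e$, so
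\[3v(\Theta)\le 3\,(e\,v(\gamma_{j})-j)<v(f+\tau).\]
Thus $v(h)=3v(\Theta)$, which proves the claim.

Put $Q=\sum_{i}t^{3i-2}N(z_{i})$. Its non-zero terms have distinct valuations modulo $D$, so either $Q=0$ or $v(Q)\equiv1\pmod 3$. Since $w\in Z$, equation \eqref{equation:main} reads $h+Q=t^{-1}$. Neither $h$ nor $Q$ has valuation $-1$, hence $v(h)=v(Q)<-1$. This is impossible modulo $3$.
\end{proof}

\section{Two twisted arrangements}\label{section:arrangements}

This section provides the input for Proposition~\ref{proposition:removal}. Fix three distinct primes different from the characteristic of $k$, and let $\nu$ be their product. We assume that $K$ contains a primitive $\nu$-th root of unity.

Since $k$ is finite or Hilbertian, there is a unit $a\in K$ whose residue is not a $p$-th power for any prime $p\mid\nu$. By Kummer theory,
\[L=K(a^{1/\nu},t^{1/\nu})\]
is Galois over $K$ with group $G=(\ZZ/\nu)^{2}$, and $L\otimes_{K}\hK$ is a field.

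\begin{lemma}\label{lemma:norm}
Let $K\subsetneq E\subset L$ be a subfield, with norm $N$. There exists $\alpha\in K^{*}$ such that $v(N(y)-\alpha N(y'))\le v(N(y))$ for all $y,y'\in E\otimes_{K}\hK$.
\end{lemma}

\begin{proof}
If the inequality fails, then $y,y'\neq0$ and $N(y/y')/\alpha$ is a unit with residue $1$. The field $E$ contains an extension $E_{0}/K$ of prime degree $p$, and norms from $E$ are norms from $E_{0}$.

If $E_{0}=K(a^{1/p})$, non-zero norms have valuation divisible by $p$, and we take $\alpha=t$. Otherwise $E_{0}=K((a^{i}t)^{1/p})$ is totally ramified. In that case the residue of a norm of valuation $0$ is a $p$-th power, and we take $\alpha=a$.
\end{proof}

\begin{lemma}\label{lemma:complex}
The group $G$ acts on a finite collapsible simplicial complex $\Delta$ so that no vertex is fixed and no face contains two vertices of the same orbit.
\end{lemma}

\begin{proof}
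By Oliver's theorem \cite[Theorem 7]{oliver}, a finite abelian group with at least three non-cyclic Sylow subgroups acts smoothly on a disc without fixed points. An equivariant triangulation \cite{illman} gives a finite contractible $G$-complex $\Sigma$ without fixed points.

Adiprasito and Benedetti \cite{ab} prove that the product of a contractible complex with a cube of sufficiently large dimension is collapsible. They also prove that a simplicial complex which is PL homeomorphic to a collapsible one becomes collapsible after finitely many barycentric subdivisions. We may thus take for $\Delta$ an iterated barycentric subdivision of $\Sigma\times[0,1]^{e}$, where $G$ acts trivially on the cube. We subdivide at least once, so the vertices of a face are barycentres of cells of distinct dimensions and lie in distinct orbits.
\end{proof}

We regard faces as sets of vertices, and we count $\emptyset$ as a face. Reading a collapse backwards, we list the faces of $\Delta$ as
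\[\tau_{1},\sigma_{1},\dots,\tau_{l},\sigma_{l},\qquad\tau_{1}=\emptyset,\qquad\sigma_{j}=\tau_{j}\sqcup\{u_{j}\},\]
so that the first $2j$ faces form a subcomplex $\Delta_{j}$. We let $\Delta_{0}$ have no faces at all. Note that $\tau_{j}$ and $\sigma_{j}$ are the only faces of $\Delta_{j}$ containing $\tau_{j}$. They are also the only subsets of $\sigma_{j}$ not in $\Delta_{j-1}$.

Let $V=V_{1}\sqcup\dots\sqcup V_{r}$ be the decomposition of the set of vertices into orbits, and put $d=|V|\ge2r$. The orbit $V_{i}$ corresponds to a subfield $K\subsetneq E_{i}\subset L$. Let $\AA_{i}$ be the affine space attached to the $K$-vector space $E_{i}$, and put
\[\AA_{V}=\AA_{1}\times\dots\times\AA_{r}.\]
Over $K^{s}$ this space has linear coordinates $y_{u}$, $u\in V$, which the Galois group permutes as it permutes the vertices. The norm of $E_{i}$ is $N_{i}(y)=\prod_{u\in V_{i}}y_{u}$.

Since $E_{i}\otimes_{K}\hK$ is a field, at a $\hK$-point the coordinates indexed by $V_{i}$ are either all zero or all non-zero. By Lemma~\ref{lemma:complex}, no face contains an orbit $V_{i}$.

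Define
\[C=\bigl\{y\in\AA_{V}:\{u:y_{u}\neq0\}\in\Delta\bigr\},\qquad B=\bigl\{(y,y')\in\AA_{V}^{2}:\{u:y_{u}y'_{u}=0\}\notin\Delta\bigr\}.\]
Both sets are closed and Galois stable, hence defined over $K$. The first one is the Stanley--Reisner variety of $\Delta$, twisted by $L/K$.

\begin{lemma}\label{lemma:cone}
We have $C(\hK)=\{0\}$. Over $K^{s}$, the trace $\ell=\sum_{u}y_{u}$ rules $C$ outside $\emptyset$.
\end{lemma}

\begin{proof}
The support of a $\hK$-point is a union of orbits, so it is a face only if it is empty.

Define $C_{j}$ like $C$, using $\Delta_{j}$; thus $C_{0}=\emptyset$ and $C_{l}=C$. Consider the function $\phi=\prod_{u\in\tau_{j}}y_{u}$ on $C_{j}$. Its zero fibre is $C_{j-1}$. For $c\ne0$, the fibre over $c$ is defined by $\phi=c$ and $y_{u}=0$ for $u\notin\sigma_{j}$. These equations do not involve $y_{u_{j}}$, so cutting along the other coordinates gives $\ell$-lines. We conclude by induction on $j$.
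\end{proof}

Choose $\alpha_{i}$ for $E_{i}$ as in Lemma~\ref{lemma:norm}, and consider the following functions on $\AA_{V}^{2}$:
\[f=\sum_{i=1}^{r}N_{i}(y),\qquad g_{i}=N_{i}(y)-\alpha_{i}N_{i}(y')\quad(1\le i\le r).\]
By a \emph{block} of $(y,y')$ we mean one of its $2r$ components in the spaces $\AA_{i}$.

\begin{lemma}\label{lemma:complement}
\begin{enumerate}[(i)]
\item Every point with a zero block lies in $B$, and every $\hK$-point of $B$ has a zero block.
\item We have $v(f)\ge\min_{i}v(g_{i})$ at every $\hK$-point of $\AA_{V}^{2}$.
\item Over $K^{s}$, $(f,g)$ rules $\AA_{V}^{2}$ outside $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
A zero block forces $\{u:y_{u}y'_{u}=0\}$ to contain an orbit, so this set is not a face. At a $\hK$-point with no zero block the set is empty, hence a face. This proves (i), and (ii) follows from Lemma~\ref{lemma:norm}.

For (iii), define $B_{j}$ like $B$, using $\Delta_{j}$; thus $B_{0}=\AA_{V}^{2}$ and $B_{l}=B$. Consider on $B_{j-1}$ the function
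\[\phi=\prod_{u\notin\sigma_{j}}y_{u}y'_{u}.\]
Its zero fibre is $B_{j}$. For $c\ne0$, the fibre over $c$ is disjoint from $B$, and it is defined by $\phi=c$ and $y_{u}y'_{u}=0$ for $u\in\tau_{j}$. Cut it along all coordinates except $y_{u_{j}}$ and $y'_{u_{j}}$. The non-empty pieces are planes.

Let $V_{i}$ be the orbit of $u_{j}$. No other vertex of $V_{i}$ lies in $\sigma_{j}$. Hence on such a plane
\[N_{i}(y)=\beta y_{u_{j}},\qquad N_{i}(y')=\beta'y'_{u_{j}},\]
with non-zero constants $\beta,\beta'$, while the norms attached to the other orbits are constant. So $f$ and $g_{i}$ are coordinates on the plane, and the other components of $g$ are constant. One more cut, along $g_{i}$, gives the required $f$-lines. We conclude by descending induction on $j$.
\end{proof}

\begin{remark}
If $B$ had no $\hK$-points, Proposition~\ref{proposition:removal} with $Z=W=\AA_{V}^{2}$ would already prove Theorem~\ref{theorem:main}. What remains is to deal with the points having a zero block. We do so by taking many blocks. Where few of them vanish we apply Lemma~\ref{lemma:complement} to the others, and where many vanish there is enough room to apply Lemma~\ref{lemma:cone}.
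\end{remark}

\section{Proof of Theorem~\ref{theorem:main}}\label{section:proof}

It is enough to construct one form without $\hK$-points, since we may multiply it by affine spaces.

We may also replace $K$ by a finite separable extension $K'$, with any extension of the valuation. Indeed, the residue field remains finite or Hilbertian \cite[Chapter 12]{fried-jarden}. The Weil restriction of a form $X$ over $K'$ is a form over $K$, and a $\hK$-point of it gives a point of $X$ over the completion of $K'$. So we may assume that we are in the situation of \S\ref{section:arrangements}.

\subsection{Definition of the sets $Z_{J}$}

Let $I=\{1,\dots,r\}\times\{1,\dots,4d+1\}$, and call the first entry of an index its \emph{type}. For $J\subset I$ put
\[M_{J}=\prod_{j\in J}\AA_{\operatorname{type}(j)},\]
so that $\dim M_{J}\ge|J|$. We write $x_{j}$ and $x_{J}$ for the projections of a point $x\in M_{I}$. Call $J$ \emph{large} if $|J|\ge4d$, and \emph{small} otherwise.

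Choose a $K$-linear map $\lambda_{J}:\AA_{V}\to M_{J}$ for every $J$, with $\lambda_{J}=0$ if $J$ is small. For $T\subset J$, let $\lambda_{J,T}$ be its composition with the projection to $M_{T}$. We require the following.
\begin{enumerate}[(a)]
\item If $J$ is large, $T\subset J$ and $|T|\ge d$, then $\lambda_{J,T}$ is injective.
\item If $J\ne J'$ are large and $T=J\cap J'$ has at least $2d$ elements, then $(y,y')\mapsto\lambda_{J,T}(y)-\lambda_{J',T}(y')$ is injective.
\end{enumerate}
Since $\dim\AA_{V}=d$, these are finitely many non-empty open conditions on the maps $\lambda_{J}$ with $J$ large. They can be met because $K$ is infinite. Define
\[Z_{J}=\lambda_{J}(C)\times M_{I\setminus J}\subset M_{I}.\]
By Lemma~\ref{lemma:cone}, the $\hK$-points of $Z_{J}$ are exactly those with $x_{J}=0$. Note that $Z_{\emptyset}=M_{I}$.

\subsection{Definition of the sets $A_{J}$}

If $J$ is small, then $I\setminus J$ contains at least two indices of each type. Choose $S_{J}\subset I\setminus J$ with exactly two indices of each type, and identify $M_{S_{J}}$ with $\AA_{V}^{2}$. If $J$ is large, put $S_{J}=\emptyset$. In both cases, put $Q_{J}=I\setminus(J\cup S_{J})$.

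Let $A_{J}$ be the closed set of points $x\in Z_{J}$ satisfying at least one of the following conditions:
\begin{enumerate}[(1)]
\item $x_{j}=0$ for some $j\in Q_{J}$;
\item $x_{T}\in\lambda_{J',T}(C)$ for some large $J'$ such that $T=J'\cap Q_{J}$ has at least $d$ elements;
\item $J$ is small and $x_{S_{J}}\in B$.
\end{enumerate}
Conditions (1) and (2) depend only on $x_{Q_{J}}$.

\begin{lemma}\label{lemma:strata}
Let $J\subset I$.
\begin{enumerate}[(i)]
\item Every $\hK$-point of $A_{J}$ lies in $Z_{J'}$ for some $J'\supsetneq J$.
\item If $J'\not\subset J$, then $Z_{J}\cap Z_{J'}\subset A_{J}$.
\item There are functions on $M_{I}$ satisfying conditions (ii) and (iii) of Proposition~\ref{proposition:removal} for $A_{J}\subset Z_{J}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A $\hK$-point $x$ of $A_{J}$ has $x_{J}=0$. It also has $x_{j}=0$ for some $j\notin J$. This is obvious in case (1), it follows from (a) and Lemma~\ref{lemma:cone} in case (2), and it follows from Lemma~\ref{lemma:complement}(i) in case (3). Hence $x\in Z_{J\cup\{j\}}$.

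(ii) Let $x$ be a geometric point of $Z_{J}\cap Z_{J'}$. If $x_{J'}=0$, then $x_{j}=0$ for some $j\notin J$, so (1) or (3) holds. Otherwise $J'$ is large, and $x_{J'}=\lambda_{J'}(y)$ with $0\ne y\in C$. If $|J'\cap Q_{J}|\ge d$, then (2) holds.

In the remaining case, $T=J\cap J'$ has more than $4d-d-2r\ge2d$ elements. By (a), $x_{T}=\lambda_{J',T}(y)$ is non-zero. But $x_{T}$ also lies in the image of $\lambda_{J,T}$. This is impossible if $J$ is small, since then $\lambda_{J}=0$, and it contradicts (b) if $J$ is large.

(iii) If $J$ is large, then $Z_{J}\simeq C\times M_{Q_{J}}$. Take a linear form $f$ in $x_{J}$ with $f\circ\lambda_{J}=\ell$, and no functions $g_{j}$. It vanishes on $Z_{J}(\hK)$. Cut along the coordinates of $M_{Q_{J}}$. Each piece is either contained in $A_{J}$ or is a copy of $C$ disjoint from $A_{J}$, and Lemma~\ref{lemma:cone} applies.

If $J$ is small, then $Z_{J}\simeq\AA_{V}^{2}\times M_{Q_{J}}$. Take the functions of Lemma~\ref{lemma:complement} on the first factor, and cut again along the coordinates of $M_{Q_{J}}$. Each piece is either contained in $A_{J}$ or is a copy of $\AA_{V}^{2}$ meeting $A_{J}$ exactly in $B$, and Lemma~\ref{lemma:complement} applies.
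\end{proof}

\subsection{Construction of the form}

List the subsets of $I$ as $J_{1},J_{2},\dots$ in order of non-increasing cardinality, and put $Y_{i}=Z_{J_{1}}\cup\dots\cup Z_{J_{i}}$. We construct forms $W_{i}$ of affine spaces, and morphisms $\pi_{i}:W_{i}\to M_{I}$, with two properties:
\begin{itemize}
\item no $\hK$-point of $W_{i}$ lies above $Y_{i}$;
\item above $M_{I}\setminus Y_{i}$, the map $\pi_{i}$ is a composition of affine bundles.
\end{itemize}
We start with $Y_{0}=\emptyset$ and $W_{0}=M_{I}$.

Suppose that $W_{i-1}$ has been constructed, and put $J=J_{i}$. Let $A\subset Z\subset W_{i-1}$ be the inverse images of $A_{J}\subset Z_{J}$, and pull back the functions $f,g$ given by Lemma~\ref{lemma:strata}(iii). We check the hypotheses of Proposition~\ref{proposition:removal}.

The sets strictly containing $J$ precede it in the list. By Lemma~\ref{lemma:strata}(i), the $\hK$-points of $A_{J}$ therefore lie in $Y_{i-1}$, and so $A(\hK)=\emptyset$. The condition on valuations is inherited from $Z_{J}$.

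It remains to rule $Z$ outside $A$. Pull back the dissection of $Z_{J}$. Pieces contained in $A_{J}$ give pieces contained in $A$. Any other piece is an $f$-line $\Lambda$, disjoint from $A_{J}$, on which $g$ is constant. No set preceding $J$ is contained in $J$, so $\Lambda$ is disjoint from $Y_{i-1}$ by Lemma~\ref{lemma:strata}(ii). Hence its inverse image is obtained from $\Lambda\simeq\AA^{1}$ by a sequence of affine bundles. Affine bundles over an affine space are trivial by the Quillen--Suslin theorem. The inverse image is thus $\Lambda\times\AA^{e}$, with $e\le\dim W_{i-1}$. Cutting along the coordinates of $\AA^{e}$ gives the required lines.

Proposition~\ref{proposition:removal} now provides $W_{i}\to W_{i-1}$, and the composition $\pi_{i}$ has both properties. The last subset in the list is $\emptyset$, and $Z_{\emptyset}=M_{I}$. The last form $W_{i}$ therefore has no $\hK$-points. This proves Theorem~\ref{theorem:main}.

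\section{Proof of Theorem~\ref{theorem:fields}}

Recall that infinite finitely generated fields are Hilbertian, and so are finitely generated transcendental extensions of any field \cite[Chapter 13]{fried-jarden}.

An infinite finitely generated field has a discrete valuation with finitely generated residue field: take a prime divisor on a normal model of finite type over $\ZZ$. A non-archimedean local field has finite residue field. The function field of a complex variety of dimension at least $2$ has a divisorial valuation, whose residue field is finitely generated and transcendental over $\CC$. In all these cases Theorem~\ref{theorem:main} gives a form without rational points.

For the converse, let $X$ be a form of $\AA^{n}$ over one of the remaining fields. If $K$ is finite with $q$ elements, the trace formula gives $|X(K)|=q^{n}$. The case $K=\CC$ is trivial, and the case $K=\RR$ is contained in \cite[\S3.5]{haution}. Finally, let $K$ be the function field of a complex curve. A smooth projective compactification of $X$ is geometrically rational, hence rationally connected. It has a rational point by \cite{ghs}, and then its rational points are Zariski dense \cite[IV.6.10]{kollar}. In particular $X(K)\ne\emptyset$.

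\end{document}
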